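# Random walks and the Lorentz gas as nonsingular Bernoulli shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a reversible null recurrent Markov shift is isomorphic to a nonsingular Bernoulli shift if and only if it is aperiodic and has infinite entropy. This is an infinite-measure counterpart of the Friedman–Ornstein theorem. We also prove that the collision map of the finite-horizon periodic Lorentz gas is isomorphic to a nonsingular Bernoulli shift, as is every aperiodic centred random walk of finite variance on $\mathbb Z$ or $\mathbb Z^2$. For random walks, finite moments of all orders below two do not suffice.

**1. Introduction.** Fix a standard Borel space $A$ and probability measures $\rho_k$, $k\in\mathbb Z$, on it. If the left-shift $T$ preserves the null sets of $\rho=\bigotimes_k\rho_k$, then $(A^{\mathbb Z},\rho,T)$ is a *nonsingular Bernoulli shift*. Two invertible nonsingular systems are *isomorphic*, written $X\cong Y$, if an equivariant measurable bijection between conull sets matches their null sets. We call a system *Bernoulli* if it is isomorphic to a nonsingular Bernoulli shift. Equivalently, it has a generator whose translates are independent under some equivalent probability measure.

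Ornstein's theory classifies i.i.d. systems [25], and it shows that many natural systems are isomorphic to them. These include mixing finite Markov chains, by Friedman and Ornstein [15], and the Sinai billiard, by Gallavotti and Ornstein [16]. Kosloff and Soo [20] took up the first part of this theory in the nonsingular setting, by constructing factor maps. We take up the second part.

A conservative ergodic system is of *type* II$_\infty$ if it has an equivalent infinite $\sigma$-finite invariant measure. Krengel [22] asked whether a Bernoulli shift can be of this type. On two symbols it cannot [9]. Berendschot and Vaes [7] constructed examples on infinite alphabets; see also [13]. These examples were built for the purpose. We show that some of the most classical systems of type II$_\infty$ are Bernoulli.

Let $P$ be an irreducible null recurrent transition matrix on a countable set, with stationary measure $\pi$. Its *Markov shift* is the shift on two-sided paths with the stationary Markov measure. It is of type II$_\infty$, and its Krengel entropy [21] is
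$$h(P)=-\sum_{a,b}\pi(a)P(a,b)\log P(a,b).$$

THEOREM 1 (Reversible chains). *The Markov shift of an irreducible reversible null recurrent chain $P$ is Bernoulli if and only if $P$ is aperiodic and $h(P)=\infty$.*

No regularity of the return probabilities is assumed. For simple random walk on an infinite connected graph, $h(P)=\sum_a\deg a\log\deg a=\infty$, so we obtain the following.

COROLLARY 2. *Simple random walk on an infinite, connected, locally finite, recurrent graph is Bernoulli if and only if the graph is not bipartite.*

Reversibility is not necessary, but it cannot simply be dropped from Theorem 1.

THEOREM 3 (Random walks). (i) *Every irreducible aperiodic centred random walk of finite variance on $\mathbb Z$ or $\mathbb Z^2$ is Bernoulli.*

(ii) *There is an irreducible aperiodic centred random walk on $\mathbb Z$, with finite moments of every order below two, that is not Bernoulli.*

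Our last result concerns a deterministic system. In the *periodic Lorentz gas*, a point moves in the plane and reflects elastically from a $\mathbb Z^2$-periodic, locally finite array of disjoint compact convex scatterers, with $C^3$ boundaries of positive curvature. The *horizon is finite* if free flights are bounded. The collision map preserves the infinite Liouville measure.

THEOREM 4 (Lorentz gas). *The collision map of a finite-horizon periodic Lorentz gas is Bernoulli.*

In all the positive statements the alphabet is $\mathbb N=\{0,1,\dots\}$. The negative statements allow any alphabet.

The closest earlier work is that of Aaronson and Keane [2] and Aaronson, Liggett and Picco [3], who obtained isomorphisms between random walks by comparing renewal sequences. We also compare renewal sequences. Zweimüller [28] found common extensions of certain infinite measure-preserving maps and Markov shifts. Kalikow's theorem [18] concerns a different object, the probability-preserving Poisson suspension of a random walk.

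The link with product measures comes from random coverings, whose uncovered points are known to form a renewal process; see Kendall [19] and Mandelbrot [24]. In the null recurrent case an i.i.d. covering leaves no point uncovered. However, forcing the origin to be uncovered keeps the intervals independent, and this produces a nonsingular Bernoulli shift.

**2. Some tools for constructing isomorphisms**

**2.1. Regenerative shifts.** Let $(E,\kappa)$ be a standard probability space of *blocks*, with a length function $\ell:E\to\{1,2,\dots\}$. The tower of height $\ell(e_0)$ over the i.i.d. system $(E^{\mathbb Z},\kappa^{\mathbb Z})$ is a *regenerative shift*, and visits to its base are *renewals*. Put $f_n=\kappa(\ell=n)$. The *renewal sequence* $u_n$ is the probability of a renewal at time $n$ given one at time $0$. Thus
$$F(z)=\sum_{n\ge1}f_nz^n,\qquad U(z)=\sum_{n\ge0}u_nz^n=\frac1{1-F(z)}.$$
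A regenerative shift is conservative and ergodic, and $\sum u_n=\infty$. Its measure is infinite exactly when $\sum nf_n=\infty$, that is, when $u_n\to0$.

Let $B$ be the i.i.d. system with uniform marginals on $[0,1]$. Let $R(u)$ be the regenerative shift whose blocks consist of a length of law $f$ and an independent uniform label.

LEMMA 5. (i) *If $X'$ is obtained from $X$ by equivariantly attaching conditionally independent labels to the times, then $X'\times B\cong X\times B$ over $X$.*

(ii) *If $X$ is regenerative with renewal sequence $u$, then $X\times B\cong R(u)$. In particular, $R(u)\times B\cong R(u)$.*

*Proof.* A label together with an independent uniform variable has a nonatomic conditional law, so the pair can be recoded bijectively as one uniform variable. For (ii), recode in the same way a block of given length $n$ together with its $n$ coordinates of $B$. ∎

Call a nonzero power series $G$ *admissible for $F$* if $0\le G\le C(F+\dots+F^M)$ coefficientwise, for some $C$ and $M$.

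LEMMA 6 (Marking). *If $G$ is admissible for $F$, then for all small $c>0$ the series $1+cGU$ generates a renewal sequence $\tilde u$ with $R(\tilde u)\cong R(u)$. Consequently, if $G$ and $G'$ are admissible for $F$ and $F'$, and $GU=G'U'$, then $R(u)\cong R(u')$.*

*Proof.* Use the label of each block of $R(u)$ to give it a colour $(m,i)$, $1\le i\le m\le M$, each with the same probability $\gamma$, and an independent uniform variable. A *pattern* is a run of $m$ blocks coloured $(m,1),\dots,(m,m)$. Distinct patterns are disjoint.

The probability that a pattern of total length $n$ starts at a given renewal is the coefficient $w_n$ of $\sum_m\gamma^mF^m$. For small $c$, the coefficients of $G$ satisfy $cg_n\le w_n$. Mark the end of such a pattern with probability $cg_n/w_n$, using the uniform variable of its last block.

Marks are stopping times and no pattern straddles a mark. Hence the marks exhibit $R(u)$ as a regenerative shift. Given a mark at $0$, there is one at $n\ge1$ with probability $c\sum_ju_jg_{n-j}$. Now apply Lemma 5(ii). ∎

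**2.2. Removing the extra randomness.**

LEMMA 7. *Let $(Z,S)$ be a nonatomic ergodic probability-preserving system, let $b:Z\to\mathbb N$ be nonintegrable, and let $\beta$ be a law that is not a point mass. The extension that attaches $b(S^nz)$ independent $\beta$-labels to time $n$ is isomorphic to $Z\times B$ over $Z$.*

*In particular, $X\times B_0\cong X\times B$ for every $X$ of type* II$_\infty$ *and every nontrivial i.i.d. system $B_0$.*

*Proof.* The sets $\{(z,i):i<b(z)\}$ and $Z\times\mathbb N$ both have infinite measure. Partition each into countably many sets of measure one. By ergodicity and Hopf's exhaustion argument, corresponding pieces can be matched by bijections of the form $(z,i)\mapsto(S^{n(z,i)}z,j(z,i))$. Moving the labels along this matching gives infinitely many independent labels at each time, and these can be recoded as one uniform variable.

For the last statement, induce $X$ on a set of finite measure and let $b$ be the return time. ∎

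The next proof extracts fair bits from the order of exchangeable symbols, following von Neumann and Elias [14]. A related device is used in [20, Section 2].

LEMMA 8 (Absorption). *A regenerative shift $X$ with countably many blocks and Shannon entropy $H(\kappa)=\infty$ is isomorphic to $R(u)$.*

*Proof.* Fix a block $e_*$ of positive probability, call the other blocks *free*, and put $\eta_i=\mathbf 1[e_i\ne e_*]$. Given $\eta$, the free blocks are i.i.d. with infinite entropy. Let $\varphi(n)$ be the expected logarithm of the number of distinct arrangements of $n$ such blocks. This number is at least the multinomial coefficient of any finite coarsening, so $\varphi(n)/n\to\infty$.

Choose a probability vector $(t_n)$ with $t_1>0$ and $\sum t_n\varphi(n)/n=\infty$. By Alpern's theorem [4], an aperiodic probability-preserving system can be partitioned into Rokhlin towers of heights $n$ and measures $t_n$. Apply this to the shift of $\eta$ induced on $\{\eta_0=1\}$. The tower bases cut the sequence of blocks into finite *groups*, as a function of $\eta$. A group has $n$ free blocks with probability proportional to $t_n/n$.

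Given $\eta$ and the multiset of free blocks in each group, the arrangements are independent and uniform. The number $N$ of arrangements of a group satisfies $\mathbb E\log N=\infty$. Split the arrangements into classes of sizes $2^b$ according to the binary expansion of $N$, and record the class. What remains is a string of $b$ fair bits. The largest class has probability above $1/2$, so $\mathbb Eb=\infty$.

Let $Z$ be the factor of the shift on groups that records $\eta$, the multisets and the classes. The total length of a group is a function on $Z$. By Lemma 7, $X$ is the tower of this height over $Z\times B$. Hence $X\cong X\times B\cong R(u)$. ∎

**2.3. Random coverings.** Let $u$ be a positive sequence with
$$u_0=1,\qquad u_n^2\le u_{n-1}u_{n+1},\qquad u_n\to0,\qquad\sum u_n=\infty.\tag{1}$$
Then $q_j=u_j/u_{j-1}$ increases to $1$. Define a law $p$ on $\mathbb N$ by $p([0,j))=q_j$, and put $p_j=p(\,\cdot\mid[0,j))$. Set
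$$\rho_k=p\quad(k\ge0),\qquad\rho_{-j}=(1-2^{-j})p_j+2^{-j}p\quad(j\ge1).\tag{2}$$

PROPOSITION 9. *Under* (1), *$u$ is a renewal sequence, the product measure* (2) *is nonsingular, and $(\mathbb N^{\mathbb Z},\rho,T)\cong R(u)$.*

*Proof.* Let the symbol $x_k$ cover the interval $(k,k+x_k]$. The site $n$ is *vacant* on the event
$$V_n=\{x:x_{n-j}<j\text{ for all }j\ge1\}.$$
Let $\nu_n$ be the product measure on $V_n$ with marginal $p_j$ at $n-j$ for $j\geq1$, and $p$ at each $k\ge n$. For $n\ge1$,
$$\nu_0(V_n)=q_1\cdots q_n=u_n,\qquad\nu_n(V_0)=\prod_{j\ge1}\frac{q_j}{q_{j+n}}=u_n.$$
Conditioned on $V_0\cap V_n$, both measures become the same product measure. Hence the $\nu_n$ agree on overlaps and define a $\sigma$-finite invariant measure $m$ on $\bigcup_nV_n$.

Under $\nu_0$, the first positive vacant site $\ell$ is a stopping time for the i.i.d. sequence $x_0,x_1,\dots$, and the process restarts there. So the vacant sites form a renewal process with renewal sequence $u$, which is recurrent since $\sum u_n=\infty$. The first return map to $V_0$ is injective and preserves $\nu_0$, so there are also infinitely many negative vacant sites. Thus $(\mathbb N^{\mathbb Z},m,T)$ is regenerative with blocks $(x_0,\dots,x_{\ell-1})$. Wald's identity gives $H(\kappa)=H(p)\,\mathbb E\ell=\infty$. By Lemma 8, the system is isomorphic to $R(u)$.

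It remains to show that $m\sim\rho$. Put $W_N=\{x:x_{-j}<j\text{ for all }j>N\}$. The union of these sets is conull for $\rho$ by the Borel–Cantelli lemma, and for $m$ because $V_{-N}\subset W_N$. The restriction of $\rho$ to $W_N$ is equivalent to the product measure $\lambda_N$ with marginal $p_j$ at $-j$ for $j>N$, and $p$ elsewhere. Comparing marginals gives
$$\lambda_N(\,\cdot\mid V_{-n})=\nu_{-n}(\,\cdot\mid W_N)\qquad(n\ge N).$$
The set $\bigcup_{n\ge N}V_{-n}$ is conull for $m$. It is also conull for $\lambda_N$, since it depends only on coordinates where $\lambda_N$ and $\nu_0$ agree. Therefore $m|_{W_N}\sim\lambda_N\sim\rho|_{W_N}$. ∎

EXAMPLE 10. The walk on $\mathbb Z$ with steps $-1,0,1$ of probabilities $\frac14,\frac12,\frac14$ has $u_n=\binom{2n}n4^{-n}$. It is isomorphic to the Bernoulli shift (2) with $p([j,\infty))=1/(2j)$ for $j\ge1$. ◊

PROPOSITION 11. *Let $u$ be a recurrent renewal sequence with $u_n\to0$. If $(u_n)_{n\ge N}$ is positive and log-convex for some $N\geq1$, then $R(u)$ is Bernoulli.*

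*Proof.* The sequence $u'_n=u_{n+N}/u_N$ satisfies (1), so $R(u')$ is Bernoulli. Let $v_0=1$ and $v_n=c\mathbf 1[n\ge N]$ for $n\ge1$, with $c$ small. Since $f'_1>0$, the series $u_Nz^N$ is admissible for $F'$, and Lemma 6 gives $R(u')\cong R(uv)$. Lemma 6 with $F(z)=z$ and $G(z)=z^N$ gives $R(v)\cong B$.

Hence $R(u)\times R(v)\cong R(u)$ is conservative and ergodic. The common renewals exhibit this product as a regenerative shift with renewal sequence $uv$. By Lemma 5, $R(u)\cong R(uv)\cong R(u')$. ∎

**3. Some restrictions on Bernoulli shifts of type II$_\infty$.** In this section, $(A^{\mathbb Z},\rho,T)$ is a Bernoulli shift of type II$_\infty$ with invariant measure $m$.

Berendschot and Vaes [8, Theorems A and 4.3] proved that such a shift is weakly mixing. They also proved that there are a $\sigma$-finite measure $\nu\sim\rho_0$ and sets $A_k$ of finite positive $\nu$-measure such that, with $\nu_k=\nu(\,\cdot\mid A_k)$,
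$$\sum_k\rho_k(A\setminus A_k)<\infty,\qquad\sum_kd_H^2(\rho_k,\nu_k)<\infty.\tag{3}$$
Here $d_H$ is the Hellinger distance.

LEMMA 12. *Given $0<\delta<1/2$, the sets $A_k$ can be chosen so that $W=\bigcap_kA_k$ satisfies $\nu_k(W)\ge1-\delta$ for all $k$, and $\nu(\,\cdot\mid W)$ is not a point mass. Moreover, $V=\prod_kA_k$ satisfies $0<m(V)<\infty$ and $m(\,\cdot\mid V)=\bigotimes_k\nu_k$.*

*Proof.* By (3), nonsingularity and Kakutani's theorem [17], we have $\bigotimes_k\nu_k\sim\rho|_V$ and $\sum_kd_H^2(\nu_k,\nu_{k+1})<\infty$. Also
$$d_H^2(\nu_k,\nu_{k+1})=1-\frac{\nu(A_k\cap A_{k+1})}{\sqrt{\nu(A_k)\nu(A_{k+1})}}\ge\frac{\nu(A_k\triangle A_{k+1})}{4\max\{\nu(A_k),\nu(A_{k+1})\}}.$$
It follows that $\nu(A_k)$ is bounded away from $0$ and $\infty$, and then that $\sum_k\nu(A_k\triangle A_{k+1})<\infty$. So $\mathbf 1_{A_k}$ converges, almost everywhere and in $L^1(\nu)$, to some $\mathbf 1_{A_\pm}$ as $k\to\pm\infty$.

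Almost every $x\in V$ returns to $V$ infinitely often in both directions, and $T^nx\in V$ requires $x_k\in A_{k-n}$. Hence $A_k\subset A_+\cap A_-$ up to a null set, which we delete. It follows that $A_+=A_-$ up to a null set. The measure $\nu|_{A_+}$ is not a point mass, since otherwise $\rho$ would charge a fixed point.

Replace $A_k$ by $A_+$ for $|k|\le N$, which preserves (3). As $N\to\infty$, the set $W$ increases to $A_+$. This gives the first assertion.

The measures $\bigotimes_k\nu_k$ and $\bigotimes_k\nu_{k-n}$ are proportional on $V\cap T^{-n}V$, with ratio
$$\lim_{K\to\infty}\prod_{|k|\le K}\frac{\nu(A_{k-n})}{\nu(A_k)}=1.$$
So they combine to form an absolutely continuous $\sigma$-finite invariant measure. By ergodicity, it is a multiple of $m$. ∎

Write $\mathcal R(x)=\{n:T^nx\in V\}$ for the set of return times. Changing a coordinate within $W$ does not affect $\mathcal R(x)$, and moving a coordinate into $W$ can only enlarge it.

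PROPOSITION 13. *A Bernoulli shift of type* II$_\infty$ *has infinite Krengel entropy.*

*Proof.* The Krengel entropy is $m(V)$ times the entropy of the induced map on $V$. Collapse $W$ to one symbol. The collapsed sequence determines $\mathcal R(x)$. Given this sequence, the coordinates lying in $W$ are i.i.d., with entropy at least some $c>0$. By Kac's formula, the Krengel entropy is therefore at least $c\,m(x_0\in W)$.

By the strong law under $\bigotimes_k\nu_k$, the set $\{x_0\in W\}$ is visited with lower frequency at least $1-\delta$. Sets of finite measure are visited with frequency zero, so $m(x_0\in W)=\infty$. ∎

The second restriction is an approximate form of the Harris correlation inequality.

PROPOSITION 14 (Association). *Let $\mathbb Q=m(\,\cdot\mid V)$. If $E$ and $E'$ are increasing events of the set $\mathcal R(x)$, then*
$$\mathbb Q(E\cap E')\ge\mathbb Q(E)\mathbb Q(E')-\delta.$$

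*Proof.* Reveal the coordinates one at a time. Fix those revealed before $x_k$, and regard the next conditional probability of $E$ as a function of $x_k$. It is constant on $W$ and maximal there. So it equals a constant minus a function $\phi\ge0$ that vanishes on $W$. Define $\phi'$ in the same way for $E'$.

By the Cauchy–Schwarz inequality, $(\int\phi\,d\nu_k)^2\le\delta\int\phi^2\,d\nu_k$. Hence $(\int\phi\,d\nu_k)^2\le2\delta\operatorname{Var}\phi$, and
$$\operatorname{Cov}(\phi,\phi')\ge-\int\phi\,d\nu_k\int\phi'\,d\nu_k\ge-\delta(\operatorname{Var}\phi+\operatorname{Var}\phi').$$
Taking expectations and summing over the martingale increments gives
$$\operatorname{Cov}(\mathbf 1_E,\mathbf 1_{E'})\ge-\delta(\operatorname{Var}\mathbf 1_E+\operatorname{Var}\mathbf 1_{E'})\ge-\delta.\qquad∎$$

**4. Proof of Theorem 1.** Reversibility enters only through the hypothesis of the next result.

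THEOREM 15. *Let $f$ be an aperiodic law on the positive integers with infinite mean. Suppose that, for a finite measure $\sigma$ on $[-1,1]$,*
$$f_n=\int t^{n-2}\,\sigma(dt)\qquad(n\ge2).\tag{4}$$
*Then $R(u)$ is Bernoulli.*

*Proof of Theorem 1.* Suppose the Markov shift is Bernoulli. Then it is weakly mixing, so $P$ is aperiodic. An isomorphism multiplies the invariant measure by a constant, so $h(P)=\infty$ by Proposition 13.

Conversely, cut the path at its visits to a state $o$. An excursion makes on average $\pi(a)P(a,b)/\pi(o)$ steps from $a$ to $b$. So $H(\kappa)=h(P)/\pi(o)=\infty$, and the Markov shift is isomorphic to $R(u)$ by Lemma 8.

Let $P_o$ be the restriction of $P$ to the states other than $o$, and put $\phi(a)=P(a,o)$ on those states. By reversibility, $P_o$ is a self-adjoint contraction of $\ell^2(\pi)$, we have $\|\phi\|^2\le\pi(o)$, and
$$f_n=\langle\phi,P_o^{\,n-2}\phi\rangle/\pi(o)\qquad(n\geq2).$$
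The spectral theorem gives (4), and Theorem 15 applies. ∎

Spectrum near $-1$ can make $u$ oscillate forever, so Proposition 11 does not apply directly. We remove that part of the spectrum by a factorization.

We use the exponential representation of Pick functions [5]. Let $J$ be a compact interval. Every measurable $\xi:J\to[0,1]$ determines a measure $\tau$ on $J$, of mass $\int\xi$, with
$$\exp\int_J\frac{\xi(t)}{w-t}\,dt=1+\int_J\frac{\tau(dt)}{w-t}\qquad(w\notin J).\tag{5}$$
Conversely, a finite measure $\tau$ on $J$ arises in this way if the right side is positive for real $w\notin J$.

*Proof of Theorem 15.* Throughout, $w=1/z$.

*Step 1: a log-convex model.* Since $f_n\to0$, the measure $\sigma$ has no atoms at $\pm1$. The measure $\tau=\sigma/(1-t)$ is finite, and $\sum_{k>n}f_k=\int t^{n-1}d\tau$ for $n\ge1$. Therefore
$$D(z):=\frac{1-F(z)}{1-z}=1+\int\frac{\tau(dt)}{w-t}.$$
As $D>0$ for $-1<z<1$, we have (5) with $J=[-1,1]$. Restricting $\xi$ to $[0,1]$ and to $[-1,0]$ gives a factorization $D=D_+D_-$, with corresponding measures $\tau_+$ and $\tau_-$ on these intervals.

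As a function of $w$, the factor $D_-$ is analytic and positive along $[1/2,1]$. The same holds for $D_+$ along $[-1,-1/2]$. By Stieltjes inversion,
$$\tau_+\asymp\tau\ \text{ on }[1/2,1],\qquad\tau_-\asymp\tau\ \text{ on }[-1,-1/2],\tag{6}$$
where $\asymp$ means comparable up to constant factors.

Define $F'$ by $1-F'=(1-z)D_+$. The coefficients of $D_+$ are $1$ and $\int t^{n-1}d\tau_+$, $n\ge1$. They decrease to $0$, because $\tau_+$ has mass at most one and no atom at $1$. So $F'$ is a probability generating function. Moreover,
$$U'=\frac1{(1-z)D_+}=\exp\int_0^1\frac{1-\xi(t)}{w-t}\,dt.$$
By (5), $(u'_n)_{n\ge1}$ is the moment sequence of a measure on $[0,1]$. It is thus log-convex, and it is positive since it is not summable. Since $D(z)\to\infty$ as $z\uparrow1$ while $D_-(1)$ is finite, $f'$ has infinite mean. By Proposition 11, $R(u')$ is Bernoulli.

We have $U'=D_-U$. By Lemma 6, it suffices to find $G'$ admissible for $F'$ such that $G=G'D_-$ is admissible for $F$.

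*Step 2: sizes of coefficients.* Put $a_n=\int_{[1/2,1)}s^n\,\sigma(ds)$. The infinite mean forces $1$ to lie in the support of $\sigma$. So $a_n$ is positive and decreasing, and $a_{n+1}/a_n\to1$. In particular, $r^n=o(a_n)$ for $0<r<1$.

Positivity of (4) for odd $n$, and monotonicity in $n$, give $\int_{t<0}|t|^nd\sigma=O(a_n)$. By (6),
$$\int|t|^n\,d\tau_-=O(a_n).$$
Splitting the next integral at $|t|=1-\varepsilon$, for arbitrary $\varepsilon>0$, we obtain
$$\int|t|^n(1-|t|)\,d\tau_-=o(a_n).\tag{7}$$

For even $n$ we have $f_n\ge a_n$. By aperiodicity, $f_k>0$ for some odd $k$. For odd $n>k$, it follows that $(f*f)_n\ge f_kf_{n-k}\ge f_ka_n$. Also $f'_n=\int t^{n-2}(1-t)\,d\tau_+$ for $n\geq2$. Using (6), we find $c>0$ such that
$$f_n+(f*f)_n\ge ca_n\quad\text{and}\quad f'_n\ge ca_n\qquad(n>k).\tag{8}$$

*Step 3: the multipliers.* Let $\alpha(z)=\sum_{n\ge0}a_nz^n$ and write $(1+z)\alpha D_-=\sum d_nz^n$. The identity
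$$\frac1{1-sz}\cdot\frac z{1-tz}=\frac1{s-t}\Big(\frac1{1-sz}-\frac1{1-tz}\Big)$$
shows that for $n\ge1$,
$$d_n=a_n+a_{n-1}+\int_{[-1,0]}\int_{[1/2,1)}\frac{s^{n-1}(1+s)-t^{n-1}(1+t)}{s-t}\,\sigma(ds)\,\tau_-(dt).$$
Here $1/2\le s-t\le2$. The first term of the numerator contributes a nonnegative $O(a_n)$. The second contributes $o(a_n)$, by (7). Hence $d_n=O(a_n)$, and $d_n>0$ for all $n$ beyond some $n_0$.

The coefficients of $D_-/(1-z)$ are $1+\int\frac{1-t^n}{1-t}\,d\tau_-\ge1$. Therefore all the partial sums $d_0+\dots+d_n$ are positive. Choose $r<1$ so close to $1$ that $\sum_{j\le n}d_jr^{n-j}>0$ for $n\le n_0$. By induction this holds for every $n$. Thus both
$$G'=\frac{z^{k+1}(1+z)\alpha}{1-rz}\qquad\text{and}\qquad G=G'D_-$$
have nonnegative coefficients. Since $a_{n-j}\le Cr^{-j/2}a_n$, these coefficients are $O(a_n)$. They vanish for $n\le k$, so both series are admissible by (8). ∎

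**5. Proof of Theorem 3**

**5.1. Finite variance.** We state the required computation in a form that also serves for Theorem 4.

LEMMA 16. *Let $Q$ be a positive definite quadratic form on $\mathbb R^d$. Let $c$ and $\lambda$ be continuous near $0$, with $c(0)>0$ and $\lambda(\theta)=1-Q(\theta)+o(|\theta|^2)$. Suppose that a real sequence $u$ satisfies, for every small $\varepsilon>0$ and some $r=r(\varepsilon)<1$,*
$$u_n=\int_{|\theta|<\varepsilon}c(\theta)\lambda(\theta)^n\,d\theta+O(r^n).$$
*Then $u$ is eventually positive and log-convex.*

*Proof.* Write $\Delta u_n=u_{n+1}-u_n$ and $\beta=d/2$. Applying $-\Delta$ multiplies the integrand by $1-\lambda$. Rescale $\theta$ by $\sqrt n$. Dominated convergence gives, for $k=0,1,2$,
$$n^{\beta+k}(-\Delta)^ku_n\to c(0)\int e^{-Q}Q^k\,d\theta=C\,\frac{\Gamma(\beta+k)}{\Gamma(\beta)},$$
where $C>0$ does not depend on $k$. Hence
$$u_nu_{n+2}-u_{n+1}^2=u_n\Delta^2u_n-(\Delta u_n)^2\sim C^2\beta\,n^{-d-2}>0.\qquad∎$$

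*Proof of Theorem 3(i).* The walk is null recurrent, and $h(P)=\infty$ because $\pi$ is counting measure. As in the proof of Theorem 1, its shift is isomorphic to $R(u)$, where $u_n$ is the probability of return to $0$ at time $n$. The characteristic function $\lambda$ of a step satisfies $|\lambda|<1$ on $[-\pi,\pi]^d\setminus\{0\}$. Fourier inversion, Lemma 16 and Proposition 11 finish the proof. ∎

**5.2. A walk that is not Bernoulli.** We arrange that, at infinitely many scales, the walk can return in either of two time windows but is very unlikely to return in both.

*Proof of Theorem 3(ii).* For $k\ge3$, put $J_k=2^{2^k}$ and $p_k=k!/J_k^2$. Let $v=5\sum p_kJ_k<1/8$. The steps $-2J_k$ and $-3J_k$, called jumps of *level* $k$, each have probability $p_k$. The steps $1$ and $-1$ have probabilities $1/4+v$ and $1/4$, and the step $0$ has the remaining probability. This walk $(X_n)$ is irreducible, aperiodic and centred, and has all moments of order below two.

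Put $n_k=1/(5p_k)$, and let $J_kY_n$ be the total size of the level-$k$ jumps between times $0$ and $n$. With probability tending to one, no jump of higher level occurs by time $4n_k$. If the jumps of level at least $k$ are replaced by $0$, a step has mean $(1+o(1))J_k/n_k$ and variance $o(J_k^2/n_k)$. By Kolmogorov's inequality,
$$\max_{0\leq n\le4n_k}\big|X_n/J_k-n/n_k+Y_n\big|\to0\quad\text{in probability}.\tag{9}$$

Let $N(I)$ count the visits to $0$ during $I$. Let $a_k\ge1$ be an integer median of $N([0,n_k/10])$ for the walk started at $0$. For $i=2,3$, put $I_i=[(i-0.1)n_k,(i+0.2)n_k]$. Let $\mathbb Q$ be any probability measure that is absolutely continuous with respect to the Markov measure $m$. We claim that:

(a) $\liminf_k\mathbb Q(N(I_i)\ge a_k)\ge1/50$ for $i=2,3$;

(b) $\mathbb Q(N(I_2)>0\text{ and }N(I_3)>0)\to0$;

(c) the variables $N([0,4n_k])/a_k$ are tight.

In total variation, $\mathbb Q$ is a limit of finite mixtures of the measures $m(\,\cdot\mid C)$, with $C$ a cylinder. So it suffices to treat a walk started from a fixed site at a fixed time.

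With probability tending to $e^{-8/5}/5>1/25$, there is exactly one level-$k$ jump by time $4n_k$, it has size $iJ_k$, and it occurs before time $n_k$. By (9), the walk then passes from negative to positive values between times $(i-0.1)n_k$ and $(i+0.1)n_k$. Its upward steps have size one, so it visits $0$. The strong Markov property at the first visit in this interval gives (a).

By (9), outside an event of vanishing probability, a visit at $n\in I_i$ forces $Y_n=i$. But $Y$ increases only by $2$ or $3$, so it cannot take both values. This gives (b).

Finally, the strong Markov property shows that an interval of length $n_k/10$ contains more than $ja_k$ visits with probability at most $2^{-j}$. This gives (c).

Suppose now that the walk is Bernoulli. Take $V$ from Lemma 12 with $\delta=10^{-4}$, and put $\mathbb Q=m(\,\cdot\mid V)$ and $\gamma=m(V)/m(X_0=0)$. Let $N'(I)$ count the visits to $V$ during $I$. By Hopf's ratio ergodic theorem [1] and (c),
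$$(N'(I_i)-\gamma N(I_i))/a_k\to0\quad\text{in probability}.$$
The events $E_i=\{N'(I_i)\ge\gamma a_k/2\}$ are increasing in the set of return times to $V$. By (a) and (b), $\liminf\mathbb Q(E_i)\ge1/50$ and $\mathbb Q(E_2\cap E_3)\to0$. This contradicts Proposition 14. ∎

**6. Proof of Theorem 4**

**6.1. The billiard.** The collision map is a skew product
$$S_\psi(x,k)=(Sx,k+\psi(x))$$
on $M\times\mathbb Z^2$. Here $(M,\mu,S)$ is the Sinai billiard on the torus, which is mixing and has finite positive entropy. The cell change $\psi$ is bounded and centred. An orbit is determined by its *itinerary*, whose symbol at each time records the present scatterer, the next scatterer and $\psi$; see [11, 16].

Call a stationary countable-valued process $(\omega_n)$ *Gibbs* if there are $C$ and $\vartheta<1$ with the following property. Whenever two futures $(\omega_n)_{n\ge0}$, from a fixed conull set, share their first $k\ge0$ symbols, the two conditional laws of the past have densities at most $1+C\vartheta^k$ with respect to each other.

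We use two published results.

(Y) Young's construction [27, Sections 1, 3 and 8] gives a Gibbs process on a countable set $I$ and a height function $r:I\to\{1,2,\dots\}$ with an exponential moment. Regard the resulting tower $(\hat M,\hat\mu)$ as a space of sequences of *states* $(i,j)$, $0\le j<r(i)$. There is a measure-preserving factor map $\Pi:\hat M\to M$, under which the state at time $0$ determines the itinerary symbol at time $0$. If $\hat x$ is in the base, then $\Pi\hat x$ determines the states of $\hat x$ at times $n\ge0$. Indeed, they record the successive Markov returns of $\Pi\hat x$ to Young's horseshoe.

(SV) The cocycle $\psi$ is nonarithmetic [26]. That is, a measurable $h$ with $|h|=1$ and $h\circ S=e^{i(t+\theta\cdot\psi)}h$ exists only if $(t,\theta)\in2\pi\mathbb Z^3$.

The map $\Pi$ need not be injective, so an isomorphism for the tower would not suffice. We repair this by coding a point by the set of all its lifts. Buzzi [10] used this idea to obtain injective codings of diffeomorphisms.

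LEMMA 17 (First returns). *The billiard is isomorphic to a tower over a Gibbs process, in which the height and the sum of $\psi$ along a column are functions of the zeroth symbol, and the height has an exponential moment.*

*Proof.* Sample lifts of $x\in M$ independently from the conditional measure of $\hat\mu$. By (Y), two lifts that are in the base at the same time agree from then on. By Poincaré recurrence, they then agree at all times. Each lift is in the base with frequency $1/\mathbb Er$, so there are at most $\mathbb Er$ distinct lifts. By ergodicity, the conditional measures are uniform on some number $d$ of lifts. Distinct lifts never share a state.

Let $s_n(x)$ be the set of the $d$ states at time $n$. This process determines the itinerary, so it is isomorphic to the billiard. It also lets us follow each lift forward: a lift moves up its column, and from the top it moves to the only base state in $s_{n+1}$.

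Fix a value $\mathbf s$ of $s_0$ with positive probability, and a state $a\in\mathbf s$. Let $x$ and $y$ be independent with law $\mu(\,\cdot\mid s_0=\mathbf s)$. For each state in $\mathbf s$, join the past of the lift of $y$ through that state to the future of the lift of $x$ through it. By the Gibbs property, each joined sequence has a law absolutely continuous with respect to $\hat\mu$. These $d$ sequences are distinct and have the same itinerary. So almost surely they are the $d$ lifts of one point, whose $s$-process has the past of $y$ and the future of $x$.

Given the state $a$ at time $0$, the measure $\hat\mu$ is equivalent to the product of its past and future marginals. The last paragraph therefore shows that, up to a null set,
$$\{\hat x:\hat x_0=a,\ s_0(\Pi\hat x)=\mathbf s\}=\Omega^-\times\Omega^+,$$
for a set $\Omega^-$ of pasts and a set $\Omega^+$ of futures. It also shows that, on this set, the past of $s$ is a function of the past of $\hat x$, and the future of $s$ is a function of the future of $\hat x$. Thus the conditional law of the past of $s$ given its future is an image of the corresponding law for $\hat x$, conditioned on $\Omega^-$.

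Cut $(s_n)$ into excursions from $\mathbf s$. If two futures share $k$ excursions, their lifts through $a$ share at least $k/r_*$ symbols of $I$, where $r_*$ is the largest height of a column meeting $\mathbf s$. Hence the excursions form a Gibbs process. Each excursion determines its length and its sum of $\psi$.

It remains to bound the return time. Fix $\varepsilon>0$ with $\mathbb Ee^{\varepsilon r}<\infty$. For a large finite set $I_0\subset I$, the Gibbs property gives
$$\mathbb E\exp\Big(\varepsilon\sum_{i=0}^nr(\omega_i)\mathbf 1[\omega_i\notin I_0]\Big)\le e^{\varepsilon(n+1)/(4d)}.$$
Apply Markov's inequality, and pass to $\hat\mu$ by the Cauchy–Schwarz inequality. Outside an event of exponentially small probability, each lift spends at most $n/(2d)$ of the times in $[0,n]$ outside the columns over $I_0$. Then $s_j$ lies in a fixed finite set $\mathcal K$ for at least half of these times.

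The bound on conditional laws proved above holds at every value in $\mathcal K$. So, by ergodicity, there are $L$ and $c>0$ such that, given any future starting in $\mathcal K$, the value $\mathbf s$ occurs among the preceding $L$ times with probability at least $c$. Reading time backward, we conclude that the probability of avoiding $\mathbf s$ on $[-L,n]$ is exponentially small in $n$. ∎

**6.2. Regeneration.** The next construction is of the kind used by Lalley [23] and by Comets, Fernández and Ferrari [12].

LEMMA 18. *The billiard, extended by conditionally independent labels, is a regenerative shift in which each block determines the sum $\chi$ of $\psi$ along it. The length $\ell$ has an exponential moment, $\mathbb E\chi=0$, and the support of $(\ell,\chi)$ generates $\mathbb Z^3$.*

*Proof.* Let $(\omega_n)$ be the process of Lemma 17, and let $g(\omega)$ be the conditional probability of $\omega_0$ given $\omega_1,\omega_2,\dots$. Let $g_k(\omega_0,\dots,\omega_k)$ be the essential infimum of $g$ on the corresponding cylinder, and put $g_{-1}=0$. Given $\omega$, choose independent labels $K_n\in\mathbb N$ with
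$$\mathbb P(K_n\le k\mid\omega)=\frac{g_k(\omega_n,\dots,\omega_{n+k})}{g(\omega_n,\omega_{n+1},\dots)}\ge\frac1{1+C\vartheta^k}.$$
Cut at the sites that are vacant for $(K_n)$ in the sense of Section 2.3.

Given the future $(\omega_n,K_n)_{n\ge0}$, the probability of specified values of $(\omega_{-j},K_{-j})_{1\le j\le N}$ is a product of terms $g_K-g_{K-1}$. If $K_{-j}<j$ for all $j$, none of these terms involves the future. So past and future are independent given a cut at $0$, and the stationary sequence of blocks is i.i.d.

The vacant set stochastically contains that of the i.i.d. covering with $q_j=(1+C\vartheta^{j-1})^{-1}$. The renewal sequence $q_1\cdots q_n$ of this covering converges exponentially fast to a positive limit. Its generating function has no zeros in the closed unit disc, so $F=1-1/U$ is analytic in a larger disc. Hence the number of symbols in a block has exponential tails.

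By the Gibbs property, the total height of $k$ consecutive columns has an exponential moment bounded by $C^k$, for some $C$. Thus $\ell$ has an exponential moment. Kac's formula gives $\mathbb E\chi=0$.

Suppose $e^{i(t\ell+\theta\cdot\chi)}=1$ almost surely. Multiplying the phases $e^{i(t+\theta\cdot\psi)}$ since the last cut gives a solution $h$, on $M\times B$, of the equation in (SV). The function $h(x,b)\overline{h(x,b')}$ is invariant on the ergodic system $M\times B\times B$. So $h$ depends only on $x$, and $(t,\theta)\in2\pi\mathbb Z^3$. This proves the last assertion. ∎

*Proof of Theorem 4.* By Lemma 18, the cells occupied at the cuts form an irreducible centred random walk of finite variance on $\mathbb Z^2$, which is recurrent. The cuts that occur in the cell $0$ therefore make the labelled Lorentz gas a regenerative shift of infinite measure. By Lemma 5, $S_\psi\times B\cong R(u)$, where
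$$U(z)=\frac1{(2\pi)^2}\int_{[-\pi,\pi]^2}\frac{d\theta}{1-\Phi(z,\theta)},\qquad\Phi(z,\theta)=\mathbb E\big[z^\ell e^{i\theta\cdot\chi}\big].$$

Since $|\chi|\le C\ell$, the function $\Phi$ is analytic near $\{|z|\le1\}\times[-\pi,\pi]^2$. On this set it equals $1$ only at $(1,0)$, where $\partial_z\Phi=\mathbb E\ell>0$. For small $\theta$, the nearby root is $z=1/\lambda(\theta)$, with
$$\lambda(\theta)=1-\frac{\mathbb E(\theta\cdot\chi)^2}{2\,\mathbb E\ell}+o(|\theta|^2).$$
For $\theta$ outside any neighbourhood of $0$, there is no root in some fixed disc of radius greater than one. By Cauchy's formula and the residue theorem, $u$ satisfies the hypothesis of Lemma 16, with $c(0)=1/(4\pi^2\mathbb E\ell)$. By Proposition 11, $S_\psi\times B$ is Bernoulli.

It remains to remove $B$. Partition $M$ into Rokhlin towers of heights $N$ and $N+1$. Let $\psi'$ be the sum of $\psi$ along the column at points of the bases, and $0$ elsewhere. Then $\psi'$ is cohomologous to $\psi$. It takes $O(N^2)$ values and vanishes off a set of measure at most $1/N$. So it generates a factor of entropy $O(N^{-1}\log N)$, which is below the entropy of $S$ for large $N$.

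Austin's relative weak Pinsker theorem [6] says that any factor of an ergodic probability-preserving system can be enlarged, with arbitrarily small increase of entropy, to a factor that has an independent i.i.d. complement. Thus $M\cong Y\times B_0$, where $\psi'$ is a function on $Y$ and $B_0$ is a nontrivial i.i.d. system. The skew product $Y_{\psi'}$ is of type II$_\infty$, being a factor of $R(u)$. By Lemma 7,
$$S_\psi\cong Y_{\psi'}\times B_0\cong Y_{\psi'}\times B\cong S_\psi\times B.\qquad∎$$

REMARK 19. We do not have a necessary and sufficient condition for a nonreversible chain to be Bernoulli. The proof of Theorem 4 uses the fact that $\psi$ takes values in a lattice, and it does not apply to the time-one map of the Lorentz flow. ◊
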